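\documentclass[a4paper,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[teo]{Example}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ND}{\mathcal{N}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Exc}{Exc}

\title{Logarithmic stability of the planar inverse conductivity problem with respect to $G$-convergence, without a priori regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\setcounter{secnumdepth}{2}

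\begin{abstract}
We prove a stability estimate for the inverse conductivity problem in the plane that assumes nothing but ellipticity bounds. If the Neumann-to-Dirichlet maps of two measurable symmetric conductivity tensors differ by $\eps$ as operators on $L^2$, then, after a quasiconformal change of variables fixing the boundary, the tensors are at distance at most $C|\log\eps|^{-\theta}$ in a metric which induces $G$-convergence. In particular, all interior potentials are determined at this rate. For divergence-free tensors no change of variables is needed. The rate is optimal apart from the value of $\theta$.
\end{abstract}

\section{Introduction}

Let a conductor occupy a bounded Lipschitz domain $\Omega\subset\R^2$, and let its conductivity be a measurable symmetric matrix $A=A(x)$ with $K^{-1}I\leq A\leq KI$. A current density $g\in L^2(\partial\Omega)$ with zero mean produces a potential $v$ such that
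$$
\left\{\begin{array}{ll}
\dive(A\nabla v)=0&\text{in }\Omega\\
A\nabla v\cdot\nu=g&\text{on }\partial\Omega.
\end{array}\right.
$$
The \emph{Neumann-to-Dirichlet map} $\ND(A)$ sends $g$ to the trace of $v$, normalized to have zero mean. Calder\'on's problem, \cite{Cal}, asks what $\ND(A)$ reveals about $A$. In the plane uniqueness is understood in full generality. Astala and P\"aiv\"arinta, \cite{AP}, proved it for bounded measurable scalar conductivities. With Lassas, \cite{ALP}, they showed that a symmetric tensor is determined up to a change of variables fixing the boundary. In dimension $3$, instead, a recent preprint, \cite{OAI}, gives a counterexample for bounded measurable scalar conductivities.

Stability estimates have so far needed more than uniqueness does. Following Alessandrini's logarithmic estimate for smooth conductivities in dimension $3$ and higher, \cite{Ale}, the planar scalar case was treated for $C^{1,\alpha}$ conductivities in \cite{BBR}, for H\"older ones in \cite{BFR}, and for those in a fractional Sobolev space in \cite{CFR}. Faraco and Prats, \cite{FP}, reached conductivities with any given integral modulus of continuity. In each of these results the estimate depends on the a priori regularity, and this cannot be avoided as long as the error is measured in an $L^p$ norm. Indeed, fine mixtures show that not even the mean value of the conductivity depends continuously on the data, \cite{AC08}.

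The topology adapted to fine mixtures is that of $G$-convergence. Its relation with boundary measurements was studied by Alessandrini and Cabib, \cite{AC07,AC08}, and by Faraco, Kurylev and Ruiz, \cite{FKR}. Rondi, \cite{Ron}, proved that $A\mapsto\ND(A)$ is continuous from $G$-convergence to the $L^2$-$L^2$ operator norm, with no assumption near the boundary. Since the tensors with given ellipticity bounds form a $G$-compact set, continuity and uniqueness imply that the inverse map is continuous modulo changes of variables. A stability result of this qualitative kind was obtained in \cite{AC07} for divergence-free tensors, see also \cite{DDO}. Such an argument gives no modulus of continuity and, as far as we know, none has been available.

We show that the modulus is logarithmic, as it is for smooth conductivities. Let $d(A,B)$ be the norm of the difference of the solution operators of $A$ and $B$, acting from $L^2$ sources and currents to $L^2(\Omega)$. This distance induces $G$-convergence. Our main result, Theorem~\ref{main}, provides a quasiconformal map $\Phi$, fixing the boundary and with distortion at most $4K^2$, such that
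$$d(\Phi_{\ast}A_1,A_2)\leq C|\log\eps|^{-\theta}\quad\text{whenever}\quad\|\ND(A_1)-\ND(A_2)\|\leq\eps\leq 1/2.$$
Here $C$ and $\theta>0$ depend on $\Omega$ and $K$ only. For divergence-free tensors we may take $\Phi$ to be the identity, Theorem~\ref{divfree}. In both cases no rate better than a power of the logarithm is possible, Proposition~\ref{optimal}. As a consequence, the least squares minimizers whose existence is proved in \cite{Ron} converge at a logarithmic rate without any regularization. Our proof does not give the value of $\theta$.

The method is to use the compactness and continuity properties of $G$-convergence at every scale, rather than once. We start from the exponentially growing solutions of \cite{AP} and from their $\dbar$-equation in the frequency $k$. As in \cite{BFR}, the data control these solutions for $|k|\leq R$, with $R$ of the order of $|\log\eps|$. For a point $z$ in the first conductor, and for each such $k$, there is a point $w(k)$ in the second conductor where the corresponding potential has, up to a negligible error, the same value. We must show that $w(k)$ hardly depends on $k$. In the works above this follows from the asymptotics of the solutions as $k\to\infty$, which are not uniform in the conductivity, and this is where regularity is used.

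We replace these asymptotics by the following observation. Any sufficiently long range of frequencies contains one at which a given conductor behaves, at most points, like a homogeneous one. At that frequency a degree argument forces $w$ to be almost holomorphic in suitable coordinates, hence almost constant. Thus the oscillation of $w$ is halved at the cost of a fixed factor in frequency, and by iteration it is bounded by a negative power of $R$.

The use of the argument principle in $k$ is due to \cite{AP}. Iterating a compactness argument across scales is a method of Avellaneda and Lin, \cite{AL}. The frequency is selected by means of the subadditive energies of \cite{DM}, whose increments are used in a similar spirit in quantitative homogenization, \cite{AS}. The last step is a quantitative form of Tartar's method of oscillating test functions, \cite{MT}, related to the use of harmonic coordinates in \cite{OZ}.

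In Section~\ref{prelim} we fix the notation and collect the known facts that we use. The results are stated in Section~\ref{results} and the stability estimates are proved in Section~\ref{proofs}. The Appendix deals with optimality.

\section{Preliminaries}\label{prelim}

We identify $\R^2$ with $\C$ and call $B_r$ the disc of radius $r$ centred at $0$. We fix $K>1$ and a bounded Lipschitz domain $\Omega$. After a dilation we may assume $\overline{\Omega}\subset B_{1/2}$. Unless otherwise stated, $C$ denotes a large constant and $a$ a small positive exponent. Both depend on $\Omega$ and $K$ only and may change from line to line.

A tensor $A$ is $K$-\emph{elliptic} if it is measurable, symmetric and $K^{-1}I\leq A\leq KI$ almost everywhere. We call $\M_K$ the class of $K$-elliptic tensors in $\Omega$, and we always extend them by $I$ outside $\Omega$. An $A$-\emph{solution} is a real $W^{1,2}_{loc}$ function $u$ with $\dive(A\nabla u)=0$.

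\subsubsection{Forward operators and $G$-convergence}

We write $\|\ND(A_1)-\ND(A_2)\|$ for the operator norm on the space of $L^2(\partial\Omega)$ functions with zero mean. It is bounded by a constant times the natural norm, that of operators from $W^{-1/2,2}(\partial\Omega)$ to $W^{1/2,2}(\partial\Omega)$.

If $f\in L^2(\Omega)$ and $g\in L^2(\partial\Omega)$ satisfy $\int_\Omega f+\int_{\partial\Omega}g=0$, let $v=v(A;f,g)$ solve
$$-\dive(A\nabla v)=f\ \text{ in }\Omega,\qquad A\nabla v\cdot\nu=g\ \text{ on }\partial\Omega,\qquad\int_\Omega v=0.$$
By Meyers' theorem, see \cite[Proposition~A.2]{Ron}, the $W^{1,p}(\Omega)$ norm of $v$ is controlled by the $L^2$ norms of the data, for some $p>2$. We set
$$d(A,B)=\sup\left\{\|v(A;f,g)-v(B;f,g)\|_{L^2(\Omega)}:\ \|f\|_{L^2(\Omega)}+\|g\|_{L^2(\partial\Omega)}\leq 1\right\}.$$

Recall that $A_m$ $G$-converges to $A$ in a bounded open set if, for every source, the solutions to the homogeneous Dirichlet problem converge weakly in $W^{1,2}_0$. We use the following properties.

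\begin{itemize}
\item[(G1)] $G$-convergence is local, and $K$-elliptic tensors are sequentially $G$-compact. If $A_m$ $G$-converges to $A$ and $A_m$-solutions $u_m$ converge weakly in $W^{1,2}_{loc}$ to $u$, then $A_m\nabla u_m\rightharpoonup A\nabla u$, and $A_m\nabla u_m\cdot\nabla u_m\to A\nabla u\cdot\nabla u$ in the sense of distributions, \cite{MT}.
\item[(G2)] Under $G$-convergence the energy of the solution with given Dirichlet data on a Lipschitz domain converges, and $\|\ND(A_m)-\ND(A)\|\to0$, \cite[Proposition~4.2 and Theorem~3.2]{Ron}.
\item[(G3)] For $A,B\in\M_K$ we have $d(A,B)+\|\ND(A)-\ND(B)\|\leq C\|A-B\|_{L^1(\Omega)}^a$, \cite[Appendix]{Ron}.
\end{itemize}

The distance $d$ induces $G$-convergence on $\M_K$. In fact, under $G$-convergence the solutions to Neumann problems converge weakly in $W^{1,2}(\Omega)$, \cite[Lemma~4.1]{Ron}. The data in the definition of $d$ form a relatively compact subset of $(W^{1,2}(\Omega))^\ast$, so $d(A_m,A)\to 0$. The converse follows from $G$-compactness.

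\subsubsection{Quasiconformal mappings}

Let $J$ be the rotation by $\pi/2$. We say that $f=u+i\tilde u\in W^{1,2}_{loc}$ is a \emph{complex solution} for $A$ if $\nabla\tilde u=JA\nabla u$. Complex solutions form a real vector space containing the constants. On a disc, every $A$-solution is the real part of one of them. They are the solutions of a Beltrami equation
\begin{equation}\label{beltrami}
\dbar f=\mu_1\partial f+\mu_2\overline{\partial f},\qquad|\mu_1|+|\mu_2|\leq\frac{K-1}{K+1},
\end{equation}
with $\mu_1=\mu_2=0$ where $A=I$. In particular they are $K$-quasiregular. For this and for (Q1)--(Q3) below we refer to \cite{AIM}.

\begin{itemize}
\item[(Q1)] $K$-quasiconformal homeomorphisms of $\C$ are uniformly quasisymmetric. Any sequence of them which is bounded at two points has a subsequence converging locally uniformly to a $K$-quasiconformal map or to a constant. A sequence of $K$-quasiregular maps which is bounded in $L^2_{loc}$ is bounded in $W^{1,p}_{loc}$ for some $p=p(K)>2$.
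\item[(Q2)] We call \emph{principal} a $K$-quasiconformal homeomorphism $\varphi$ of $\C$ which is conformal outside $\overline{B_1}$ and satisfies $\varphi(z)=z+O(1/z)$. If $|\mu|\leq\frac{K-1}{K+1}\chi_{B_1}$, the equation $\dbar\varphi=\mu\partial\varphi$ has a principal solution, and its bounded solutions in $\C$ are constant. Principal maps satisfy $|\varphi(z)-z|\leq3$ and
$$C^{-1}|z-z'|^K\leq|\varphi(z)-\varphi(z')|\leq C|z-z'|^{1/K}\quad\text{for any }z,z'\in B_{10}.$$
\item[(Q3)] A nonconstant, locally quasiregular map on a domain is open and discrete, and its local index is at least $1$ at every point.
\item[(Q4)] If $A$ is smooth and a complex solution is injective near a point, then its differential at that point is invertible. This follows from the expansion of solutions at critical points, \cite{HW}.
\item[(Q5)] Let $F$, $F'$ be complex solutions in $\C$ for a $K$-elliptic tensor. If all their nontrivial real linear combinations are homeomorphisms, then $\nabla\Re F$ and $\nabla\Re F'$ are linearly independent almost everywhere, \cite{AN,AJ}.
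\end{itemize}

Finally, let $\G$ be the set of $4K^2$-quasiconformal homeomorphisms of $\C$ which are the identity outside $\Omega$. For $\Phi\in\G$ and $A\in\M_K$, the push-forward
$$\Phi_\ast A=\frac{D\Phi\,A\,D\Phi^T}{\det D\Phi}\circ\Phi^{-1}$$
belongs to $\M_{4K^3}$. Composition with $\Phi^{-1}$ transforms real or complex solutions for $A$ into those for $\Phi_\ast A$, and $\ND(\Phi_\ast A)=\ND(A)$.

\section{Stability of the reconstruction}\label{results}

We state our results here and postpone the longer proofs. The main one is the following.

\begin{teo}\label{main}
There exist $C$ and $\theta>0$, depending on $\Omega$ and $K$ only, with the following property. Let $A_1,A_2\in\M_K$ and $0<\eps\leq1/2$ satisfy
\begin{equation}\label{data}
\|\ND(A_1)-\ND(A_2)\|\leq\eps.
\end{equation}
Then there exists $\Phi\in\G$ such that
$$d(\Phi_\ast A_1,A_2)\leq C|\log\eps|^{-\theta}.$$
\end{teo}

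In particular, the potentials $v_1$ and $v_2$ produced in the two conductors by any current $g$ satisfy, up to an additive constant,
$$\|v_1\circ\Phi^{-1}-v_2\|_{L^2(\Omega)}\leq C|\log\eps|^{-\theta}\|g\|_{L^2(\partial\Omega)}.$$
The change of variables is needed even for scalar conductivities, although these are uniquely determined.

\begin{exam}
Let $\Phi$ be a smooth diffeomorphism, equal to the identity outside a compact subset of $\Omega$, with $\Phi_\ast I\neq I$. For $K$ large there are scalar conductivities $A_m,B_m\in\M_K$ which $G$-converge to $I$ and to $\Phi_\ast I$ respectively, \cite[Proposition~2.2]{Ron}. By (G2) we have $\|\ND(A_m)-\ND(B_m)\|\to0$, whereas $d(A_m,B_m)\to d(I,\Phi_\ast I)>0$.
\end{exam}

It is not needed for tensors with divergence-free columns, which describe the traction state of a membrane, \cite{AC07}.

\begin{teo}\label{divfree}
Under the assumptions of Theorem~\textnormal{\ref{main}}, suppose also that $\dive A_1=\dive A_2=0$ in $\Omega$. Then $d(A_1,A_2)\leq C|\log\eps|^{-\theta}$, for some $C$ and $\theta>0$ depending on $\Omega$ and $K$ only.
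\end{teo}

Only the exponent can be improved in these estimates.

\begin{prop}\label{optimal}
There exists $C$ such that, for a sequence of values $\eps\to0$, one can find smooth divergence-free $A_1,A_2\in\M_K$, equal to $I$ near $\partial\Omega$, which satisfy \eqref{data} and
$$d(A_1,A_2)\geq C^{-1}|\log\eps|^{-3},\qquad\inf_{\Phi\in\G}d(\Phi_\ast A_1,A_2)\geq|\log\eps|^{-C}.$$
\end{prop}

\subsubsection{Least squares}

Let $\hat\Lambda$ be a measured Neumann-to-Dirichlet map. By (G1) and (G2), as observed in \cite{Ron}, the problem
\begin{equation}\label{ls}
\min_{A\in\M_K}\|\ND(A)-\hat\Lambda\|
\end{equation}
has a solution. We obtain an error bound for all of its solutions.

\begin{cor}
Let $A_0\in\M_K$ satisfy $\|\ND(A_0)-\hat\Lambda\|\leq\eps$, with $0<\eps\leq1/4$. For any solution $\hat A$ to \eqref{ls} there exists $\Phi\in\G$ such that $d(\Phi_\ast\hat A,A_0)\leq C|\log\eps|^{-\theta}$.
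\end{cor}

\begin{proof}
By minimality $\|\ND(\hat A)-\ND(A_0)\|\leq2\eps$, and Theorem~\ref{main} applies.
\end{proof}

\section{Stability with respect to $G$-convergence}\label{proofs}

\subsubsection{Exponentially growing solutions}

The first lemma is essentially contained in \cite{AP,ALP,BFR}. We prove it in the form that we need.

\begin{lem}\label{cgo}
Let $A\in\M_K$ and let $p>2$ be close to $2$. For any $c,k\in\C$ there is a unique complex solution $f_c(\cdot,k)$ in $\C$ such that $e^{-kz}f_c(z,k)\to c$ as $z\to\infty$. It is real linear in $c$, and smooth in $k$ with values in $W^{1,p}_{loc}$. Moreover, the following properties hold.
\begin{itemize}
\item[\textnormal{(i)}] For $c\neq0$ we have $f_c(z,k)=c\,e^{\Psi_{c,k}(z)}$, where $\Psi_{c,k}(z)$ is jointly continuous, $\Psi_{c,0}=0$, and $\Psi_{c,k}/k$ is principal for $k\neq0$.
\item[\textnormal{(ii)}] As $k\to0$ we have $f_c(\cdot,k)=c+F_{ck}+O(|k|^2)$, where $F_c$ is a complex solution, real linear in $c$, and $F_c/c$ is principal for $c\neq0$.
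\item[\textnormal{(iii)}] There is a smooth function $\tau$, with $\tau(0)=0$, such that the following holds. Let $T$ be a real valued, continuous linear functional on the complex solutions in $W^{1,2}(B_r)$, for some $r$. Define $U(k)\in\C$ by $Tf_c(\cdot,k)=\Re(cU(k))$ for all $c$. Then
\begin{equation}\label{vekua}
\partial_{\bar k}U=\tau\overline{U}.
\end{equation}
\item[\textnormal{(iv)}] Let $h\in W^{1,p}_{loc}(\C)$ satisfy $\dbar h=\mu_1\partial h+\mu_2\overline{\partial h}+\gamma$, with $\gamma$ supported in $B_3$, and let $e^{-kz}h\to0$ at infinity. Then $|h|\leq Ce^{C|k|}\|\gamma\|_{L^\infty}$ in $B_3$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\mathcal{C}$ and $\mathcal{S}$ be the Cauchy and Beurling transforms, and take $p$ such that $\frac{K-1}{K+1}\|\mathcal{S}\|_{L^p\to L^p}<1$.

We begin with (iv). Write the equation as $\dbar h=\mu\partial h+\gamma$, with $|\mu|\leq|\mu_1|+|\mu_2|$, and let $\varphi$ be the principal solution for $\mu$. Then $h_1=e^{-k\varphi}h$ vanishes at infinity and $\dbar h_1=\mu\partial h_1+e^{-k\varphi}\gamma$. Hence $h_1=\mathcal{C}(I-\mu\mathcal{S})^{-1}(e^{-k\varphi}\gamma)$. This gives (iv), and also the uniqueness of $f_c$.

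We look for $f_c=e^{kz}(c+\mathcal{C}\omega)$ with $\omega\in L^p(B_1)$. Equation \eqref{beltrami} becomes
$$\omega=\mu_1(\mathcal{S}\omega+k\mathcal{C}\omega+kc)+\mu_2e^{\overline{kz}-kz}\,\overline{(\mathcal{S}\omega+k\mathcal{C}\omega+kc)}.$$
The real linear operator acting on $\omega$ is invertible plus compact, is injective by (iv), and depends smoothly on $k$. Existence and smoothness follow.

Next, $f_c$ solves an equation $\dbar f=\mu\partial f$. If $\varphi$ is its principal solution, then $e^{-k\varphi}f_c$ solves the same equation and tends to $c$, so it is constant. We set $\Psi_{c,k}=k\varphi$. This is the branch of $\log(f_c/c)$ which equals $kz+o(1)$ at infinity, so it is jointly continuous. Thus (i) holds.

Let $k=k_1+ik_2$, and write $f_c=e^{kz}(c+(b_1c+b_2\bar c)/z+\ldots)$ for $|z|>1$. The coefficients $b_1$, $b_2$ are smooth in $k$ and vanish at $k=0$. Differentiating this expansion and using uniqueness, we find
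\begin{equation}\label{kder}
\partial_{k_2}f_c-\partial_{k_1}f_{ic}=f_{2ib_2\bar c}.
\end{equation}
Applying $T$ we obtain $\partial_{k_2}U-i\partial_{k_1}U=-2i\,\overline{b_2}\,\overline{U}$, which is \eqref{vekua} with $\tau=\overline{b_2}$.

Finally, $F_c=\partial_{k_1}f_c(\cdot,0)$ is a complex solution equal to $cz+O(1/z)$ at infinity. By (Q2) it is $c$ times a principal map, and (ii) follows from \eqref{kder} at $k=0$.
\end{proof}

We need an elementary remark on real linear maps $Xc=\alpha c+\beta\bar c$ with $|\alpha|>|\beta|$. The transpose of $X$ for the pairing $\Re(\xi c)$ is $X^t\xi=\alpha\xi+\bar\beta\bar\xi$. Suppose that $X$ depends continuously on $k\in\C$ and is the identity for $k=0$. Then $X$ has a unique continuous lift $\tilde X$, a homeomorphism of $\C$ with $\exp(\tilde Xs)=Xe^s$ which is the identity for $k=0$. The set of its displacements is
\begin{equation}\label{displ}
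\Delta(X)=\{\tilde Xs-s:\ s\in\C\}=\{\log\alpha+\log(1+\zeta):\ |\zeta|=|\beta/\alpha|\},
\end{equation}
with the continuous branch of $\log\alpha$ and the principal branch of $\log(1+\zeta)$. Hence $\Delta(X^t)=\Delta(X)$, and the imaginary parts of any two elements of $\Delta(X)$ differ by less than $\pi$.

We apply this to the maps $Z(w,k)c=f_c(w,k)$, which are invertible by (i) and have positive determinant by continuity, and to $Y(w,k)=Z(w,k)^t$. Thus
$$\Re(\xi f_c(w,k))=\Re(c\,Y(w,k)\xi),$$
and $k\mapsto Y(w,k)\xi$ solves \eqref{vekua} for every $w$ and $\xi$. The remark gives
\begin{align}
&\Delta(Y(w,k))=\{\Psi_{c,k}(w):\ c\neq0\},\label{d1}\\
&\Delta(Y(w',k)^{-1}Y(w,k))=\{\Psi_{c,k}(w)-\Psi_{c,k}(w'):\ c\neq0\},\label{d2}\\
&|\Im\Psi_{c,k}(w)-\Im\Psi_{1,k}(w)|<\pi.\label{d3}
\end{align}
For $|\xi|=1$ we define
$$H_\xi(w,k)=\frac1k\log\frac{Y(w,k)\xi}{\xi}.$$
Here and below, logarithms of functions equal to $1$ at $k=0$ are the continuous branches vanishing there. By (ii), $H_\xi$ extends continuously to $k=0$, and
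\begin{equation}\label{H0}
\Re(\xi F_c(w))=\Re(c\,\xi H_\xi(w,0)).
\end{equation}

\begin{lem}\label{homeo}
Let $A\in\M_K$ be smooth in $\C$. Then $|H_\xi(w,k)-w|\leq3$, and $(w,k)\mapsto(H_\xi(w,k),k)$ is a homeomorphism of $\C^2$.
\end{lem}

\begin{proof}
The bound follows from \eqref{d1} and (Q2). Let $k\neq0$. For every $c\neq0$ the function $f_c(\cdot,k)$ is locally injective, so by (Q4) the gradient of $\Re(c\,Y(\cdot,k)\xi)$ never vanishes. Hence $H_\xi(\cdot,k)$ is a local diffeomorphism. The same holds for $k=0$ by \eqref{H0}. Being proper, $H_\xi(\cdot,k)$ is a bijection of $\C$, and we conclude by invariance of domain.
\end{proof}

\subsubsection{Choice of a good frequency}

The next lemma is our substitute for the asymptotics of $\Psi_{c,k}$. It says that, at a suitable frequency, all phases are asymptotically proportional.

\begin{lem}\label{good}
Let $A_m$ be $K$-elliptic tensors in $\C$, and let $1\leq n'_m\leq n_m$ with $n_m/n'_m\to\infty$. There exist $\lambda_m$, with $\lambda_m/n'_m\to\infty$ and $n_m/\lambda_m\to\infty$, such that the following holds along any subsequence.

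Let $\Psi_m$, $\Psi'_m$ be $K$-quasiconformal homeomorphisms of $\C$ such that $e^{\Psi_m}$ and $e^{\Psi'_m}$ are complex solutions for $A_m$. Assume that, locally uniformly,
$$\psi_m=\frac{\Psi_m-\Psi_m(0)}{\lambda_m}\to\psi,\qquad\psi'_m=\frac{\Psi'_m-\Psi'_m(0)}{\lambda_m}\to\psi',$$
and that $\psi$ is not constant. Then $\psi'$ is a complex multiple of $\psi$.
\end{lem}

\begin{proof}
\emph{Step 1. The choice of $\lambda_m$.} For a tensor $A$ and a square $Q$, define the symmetric matrix $\mathbf{a}(Q)$ by
$$\mathbf{a}(Q)e\cdot e=\min\left\{\langle A\nabla u\cdot\nabla u\rangle_Q:\ u=e\cdot x\text{ on }\partial Q\right\},$$
where $\langle\cdot\rangle_Q$ is the mean value on $Q$. Let $\mathbf{a}_j$ be the function equal to $\mathbf{a}(Q)$ on each dyadic square $Q$ of side $2^{-j}$. Since $\langle A^{-1}\rangle_Q^{-1}\leq\mathbf{a}(Q)\leq\langle A\rangle_Q$, we have $\mathbf{a}_j\to A$ almost everywhere.

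Let $Q$ be dyadic, of side at least $2^{-j}$. Gluing minimizers gives $\mathbf{a}(Q)\leq\langle\mathbf{a}_j\rangle_Q$. The scalar product of two nonnegative matrices is nonnegative, so for the Frobenius norm
\begin{equation}\label{submart}
\langle|\mathbf{a}_j-\mathbf{a}(Q)|^2\rangle_Q\leq\langle|\mathbf{a}_j|^2\rangle_Q-|\mathbf{a}(Q)|^2.
\end{equation}
Applying this on subsquares, we see that the right hand side is nondecreasing in $j$.

Fix a positive integrable weight $\varpi$ which is constant on each dyadic square of side $1$. For $A=A_m$, the numbers $I_m(j)=\int\varpi|\mathbf{a}_j|^2$, $j\geq0$, are nondecreasing in $j$ and uniformly bounded. Let $t_m$ be the integer part of $(\log_2(n_m/n'_m))^{1/2}$. The middle third of $[\log_2n'_m,\log_2n_m]$ contains a diverging number of disjoint intervals $[j-t_m,j+t_m]$ with $j$ an integer. So it contains an integer $j_m$ such that
\begin{equation}\label{pigeon}
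I_m(j_m+t_m)-I_m(j_m-t_m)\to0.
\end{equation}
We set $\lambda_m=2^{j_m}$.

\emph{Step 2. Good squares.} Fix $L$, a power of $2$, a number $M>1$, and $\zeta\in C_0^\infty(Q_0)$ with $0\leq\zeta\leq1$, where $Q_0$ is the unit square. Given $\eta_m\to0$, call a dyadic square $Q$ of side $L/\lambda_m$ \emph{good} if
$$\langle|D\psi_m|^2+|D\psi'_m|^2\rangle_Q\leq M^2\quad\text{and}\quad\langle|\mathbf{a}_{j_m+t_m}|^2\rangle_Q-|\mathbf{a}(Q)|^2\leq\eta_m.$$
By (Q1) and \eqref{pigeon}, if $\eta_m\to0$ slowly enough, the other squares meeting a given compact set have total area $O(M^{-2})+o(1)$. Let $\zeta_Q$ be the copy of $\zeta$ on $Q$. We claim that
\begin{equation}\label{claim}
\limsup_m\ \sup_{Q\text{ good}}\frac1{|Q|}\left|\int\zeta_Q\,d\psi_m\wedge d\psi'_m\right|\leq\frac{CM\|\nabla\zeta\|_{L^\infty}}{L}.
\end{equation}

Take any sequence of good squares and rescale them to $Q_0$. Up to a subsequence, the rescaled tensors $G$-converge to some $A_\infty$. By \eqref{submart} and (G2), the matrices $\mathbf{a}(Q')$ of $A_\infty$ are the same for all dyadic $Q'\subset Q_0$. Hence $A_\infty$ is constant.

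The gradients of the rescaled $\Psi_m$, $\Psi'_m$ have $L^2(Q_0)$ norm at most $LM$. Subtracting constants in $\R+2\pi i\mathbb{Z}$ preserves the equation for their exponentials. So we may assume that they converge to some $\Psi$, $\Psi'$, weakly in $W^{1,2}(Q_0)$ and, by (Q1), locally uniformly. By (G1), $e^\Psi$ and $e^{\Psi'}$ are complex solutions for $A_\infty$.

Let $\sigma=\sqrt{\det A_\infty}$. If $u+i\tilde u$ is a complex solution for $A_\infty$, then $u+i\tilde u/\sigma$ is holomorphic in the variable $A_\infty^{-1/2}x$. Define the smooth periodic function $\vartheta$ by $e^{\vartheta(t)+it}=\cos t+i\sigma^{-1}\sin t$ and $\vartheta(0)=0$. Then $\hat\Psi=\Psi+\vartheta(\Im\Psi)$ and $\hat\Psi'=\Psi'+\vartheta(\Im\Psi')$ are holomorphic in that same variable, so $d\hat\Psi\wedge d\hat\Psi'=0$. Therefore
$$d\Psi\wedge d\Psi'=d(\Psi-\hat\Psi)\wedge d\Psi'+d\hat\Psi\wedge d(\Psi'-\hat\Psi').$$
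Since $\|\vartheta\|_{C^1}\leq C$, an integration by parts gives $|\int\zeta\,d\Psi\wedge d\Psi'|\leq CLM\|\nabla\zeta\|_{L^\infty}$. By the weak continuity of Jacobians, the quantity in \eqref{claim} converges along our subsequence to $L^{-2}|\int\zeta\,d\Psi\wedge d\Psi'|$. The claim is proved.

\emph{Step 3. Conclusion.} By (Q1), $d\psi_m\wedge d\psi'_m$ is bounded in $L^{p/2}_{loc}$. Let $\chi\in C_0^\infty(\C)$. We split $\int\chi\,d\psi_m\wedge d\psi'_m$ by means of the functions $\zeta_Q$, with $Q$ good. We use \eqref{claim} and the uniform continuity of $\chi$ on the good squares, and H\"older's inequality on the remainder. This yields
$$\left|\int\chi\,d\psi\wedge d\psi'\right|\leq C'\left(\frac{M\|\nabla\zeta\|_{L^\infty}}{L}+\big(M^{-2}+|Q_0\cap\{\zeta\neq1\}|\big)^{1-2/p}\right),$$
with $C'$ independent of $L$, $M$ and $\zeta$. We let first $L\to\infty$, then $M\to\infty$ and $|Q_0\cap\{\zeta\neq1\}|\to0$. Thus $d\psi\wedge d\psi'=0$, which means that $\psi'\circ\psi^{-1}$ is entire. It is injective or constant and it fixes $0$, so it is linear.
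\end{proof}

\subsubsection{Localization}

We now show that a solution of \eqref{vekua} which has no zeros in a large disc comes, approximately, from evaluation at one point. For $A=I$ this is the Schwarz lemma applied to $k^{-1}\log U$, as in the classical proof of the Gleason--Kahane--\.Zelazko theorem.

\begin{prop}\label{local}
Let $A\in\M_K$ be smooth in $\C$, let $|\xi|=1$ and $R\geq2$. Let $U$ be a smooth solution of \eqref{vekua} without zeros in $\overline{B_R}$, such that $U(0)=\xi$ and $|\log(U(k)/\xi)|\leq5|k|$. Define $w(k)$ by
$$H_\xi(w(k),k)=\frac1k\log\frac{U(k)}{\xi}.$$
Then $|w(k)-w(0)|\leq CR^{-a}$ for $|k|\leq\sqrt R$.
\end{prop}

Since $\tau(0)=0$, the right hand side in the definition of $w$ is continuous at $k=0$. By Lemma~\ref{homeo}, $w$ is well defined and continuous, and $|w|\leq8$.

For $y\in\C$ and $k\in B_R$ we set
$$g_y(k)=\log\frac{Y(y,k)^{-1}U(k)}{\xi}=\tilde Y(y,k)^{-1}\tilde Y(w(k),k)s_0-s_0,\qquad e^{s_0}=\xi.$$
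These functions have three properties.
\begin{itemize}
\item[(a)] $g_y$ is locally quasiregular.
\item[(b)] $g_y(k)=0$ if and only if $k=0$ or $w(k)=y$. If $w(0)\neq y$, the zero at $k=0$ has index $1$.
\item[(c)] For any $y$ and $k$ there is $c\neq0$ such that $g_y(k)=\Psi_{c,k}(w(k))-\Psi_{c,k}(y)$.
\end{itemize}
Property (a) is a basic fact in Bers' theory of pseudoanalytic functions, \cite{Ber}. Write $Y(y,k)^{-1}U=q_1+iq_2$, so that $U=q_1U_1+q_2U_2$ with $U_1=Y(y,k)1$ and $U_2=Y(y,k)i$. Since $U$, $U_1$, $U_2$ solve \eqref{vekua} and $q_1$, $q_2$ are real, we have $\partial_{\bar k}q_1+(U_2/U_1)\partial_{\bar k}q_2=0$. As $U_2/U_1$ is continuous with positive imaginary part, $q_1+iq_2$ is locally quasiregular. Property (b) follows from Lemma~\ref{homeo} and from the expansion $g_y(k)=k(H_\xi(w(0),0)-H_\xi(y,0))+O(|k|^2)$. Property (c) is \eqref{d2}.

Put $x=w(0)$. For $\rho,n>0$, let $V(\rho,n)$ be the connected component containing $0$ of the bounded open set
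$$\{k\in\C:\ |\Psi_{1,k}(x+\rho)-\Psi_{1,k}(x)|<n\}.$$
We say that $\mathcal{P}(\rho,n)$ holds if $\overline{V(\rho,n)}\subset B_R$ and $|w-x|\leq\rho$ on $\overline{V(\rho,n)}$.

\begin{lem}\label{halving}
There exists $C_0\geq2$, depending on $K$ only, such that $\mathcal{P}(\rho,n)$ implies $\mathcal{P}(\rho/2,n/C_0)$ whenever $n\geq C_0$.
\end{lem}

\begin{proof}
Suppose that for each $m$ the statement fails with $C_0=m$, for some data carrying the index $m$, with $n_m\geq m$. We translate and dilate the space variable so that $x_m=0$ and $\rho_m=1$. The tensors are still $K$-elliptic in $\C$, the maps $\Psi^m_{c,k}$ are still $K$-quasiconformal for $k\neq0$, and \eqref{d3} and (a)--(c) are unchanged.

\emph{Step 1. Asymptotics.} Let $\lambda_m$ be given by Lemma~\ref{good} with $n'_m=n_m/m$, and set
$$\kappa_m(k)=\frac{\Psi^m_{1,k}(1)-\Psi^m_{1,k}(0)}{\lambda_m},\qquad V_m^M=V_m(1,M\lambda_m).$$
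For fixed $M$ and large $m$ we have $\overline{V_m^M}\subset V_m(1,n_m)$, so that $|w_m|\leq1$ there. Moreover $|\kappa_m|=M$ on $\partial V_m^M$.

Choose $k_m$ with $|\kappa_m(k_m)|=1$. Along a subsequence, $\kappa_m(k_m)$ converges, and the maps $\Psi^m_{1,k_m}$, normalized so as to fix $0$ and $1$, converge to a $K$-quasiconformal map $\psi$. We claim that
\begin{equation}\label{phases}
\frac{\Psi^m_{c,k}(y)-\Psi^m_{c,k}(0)}{\lambda_m}=\kappa_m(k)\psi(y)+o(1)
\end{equation}
uniformly for $c\neq0$, $|\kappa_m(k)|\leq M$ and $|y|\leq M$. To see this, take any sequences of such $c$ and $k$, with $\kappa_m(k)\to\kappa$. For $c=1$, by (Q1) and Lemma~\ref{good}, the left hand side converges to $\kappa\psi$. For general $c$ its imaginary part converges to $\Im(\kappa\psi)$, by \eqref{d3}. It is then locally bounded by quasisymmetry. Each of its limits is a multiple of $\psi$ by Lemma~\ref{good}, hence equals $\kappa\psi$. This proves \eqref{phases}.

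Let $G_m(k)=\kappa_m(k)\psi(w_m(k))$. By (c) and \eqref{phases}, for every $M$,
\begin{equation}\label{lines}
\frac{g^m_y(k)}{\lambda_m}=G_m(k)-\psi(y)\kappa_m(k)+o(1)
\end{equation}
uniformly for $k\in\overline{V_m^M}$ and for $y$ in bounded sets. On $\overline{V_m^M}$ we have $|G_m|\leq\ell|\kappa_m|$, where $\ell=\max_{\overline{B_1}}|\psi|$.

\emph{Step 2. Degrees.} Let $|\psi(y)|>\ell$, so that $|y|>1$. By (b), the only zero of $g^m_y$ in $\overline{V_m^M}$ is $k=0$, and it has index $1$. By \eqref{lines}, $|g_y^m|/\lambda_m\geq M(|\psi(y)|-\ell)-o(1)$ on $\partial V_m^M$. By (a) and (Q3) we infer that, for large $m$,
\begin{equation}\label{once}
\begin{gathered}
g^m_y/\lambda_m\text{ takes exactly once in }V_m^M\\
\text{every value of modulus less than }M(|\psi(y)|-\ell)/2.
\end{gathered}
\end{equation}
This holds locally uniformly in $y$. Furthermore, by \eqref{lines}, $g_y^m$ is homotopic to $-\psi(y)\kappa_m$ as a map from $\partial V_m^M$ to $\C\setminus\{0\}$. Hence
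\begin{equation}\label{degone}
\deg(\kappa_m,V_m^M,\kappa)=1\quad\text{for any }|\kappa|<M.
\end{equation}

\emph{Step 3. The limit is a Lipschitz graph.} Passing to a subsequence, for every integer $M$ the compact sets $(\kappa_m,G_m)(\overline{V_m^M})\subset\C^2$ converge in the Hausdorff distance. Let $\Gamma$ be the union of their limits. It contains $(0,0)$ and, by \eqref{degone}, its projection on the first factor is all of $\C$.

Let $(\kappa,G)$, $(\kappa',G')\in\Gamma$ with $\kappa\neq\kappa'$ be limits along points $k_m$, $k'_m$, and let $b=(G-G')/(\kappa-\kappa')$. Suppose that $|b|>\ell$. By \eqref{lines}, the continuous maps
$$y\mapsto\frac{g_y^m(k_m)-g_y^m(k'_m)}{\lambda_m}$$
converge locally uniformly to the homeomorphism $y\mapsto(\kappa-\kappa')(b-\psi(y))$. So they vanish at points $y_m\to\psi^{-1}(b)$. Thus $g^m_{y_m}/\lambda_m$ takes the same value at the distinct points $k_m$ and $k'_m$, and this value is bounded in $m$. For $M$ large this contradicts \eqref{once}.

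Therefore $|G-G'|\leq\ell|\kappa-\kappa'|$. Comparing with a third point of $\Gamma$ whose first coordinate tends to $\kappa$, we see that this holds also when $\kappa=\kappa'$. So $\Gamma$ is the graph of a Lipschitz function $G:\C\to\C$ with $G(0)=0$, and $G_m=G\circ\kappa_m+o(1)$ uniformly on $\overline{V_m^M}$.

\emph{Step 4. The limit is linear.} Suppose that $G$ is differentiable at $\kappa_0$ and that $\dbar G(\kappa_0)\neq0$. Choose $y$ with $\psi(y)=\partial G(\kappa_0)$ and set $h(\kappa)=G(\kappa)-\psi(y)\kappa$. The differential of $h$ at $\kappa_0$ is invertible and reverses the orientation. Hence $\deg(h,D,h(\kappa_0))=-1$ for a small disc $D$ centred at $\kappa_0$.

Take $M$ with $\overline D\subset B_M$ and let $O_m=V_m^M\cap\kappa_m^{-1}(D)$. Then $\kappa_m(\partial O_m)\subset\partial D$. By \eqref{degone} and the product formula, $\deg(h\circ\kappa_m,O_m,h(\kappa_0))=-1$. By \eqref{lines}, $g^m_y/\lambda_m$ has the same degree for large $m$, which contradicts (a) and (Q3).

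So $\dbar G=0$ almost everywhere. Being entire and Lipschitz, $G$ has the form $G(\kappa)=\psi(y_0)\kappa$ for some $y_0$.

\emph{Step 5. Conclusion.} Let $|y|\leq1$ and $|y-y_0|\geq1/8$. On $\partial V_m^1$ we have $g_y^m/\lambda_m=(\psi(y_0)-\psi(y))\kappa_m+o(1)$, uniformly in $y$. By \eqref{degone}, $\deg(g^m_y,V_m^1,0)=1$ for large $m$, so $k=0$ is the only zero of $g^m_y$ in $V_m^1$. By (b) and by continuity, $|w_m-y_0|\leq1/8$ on $\overline{V_m^1}$. Since $w_m(0)=0$, it follows that $|w_m|\leq1/4$ there.

Finally, by quasisymmetry, $|\kappa_m|\leq Cn_m/(m\lambda_m)$ on the closure of the set $V_m(1/2,n_m/m)$, and this bound tends to $0$. This closure is connected and contains $0$, so it lies in $V_m^1$. Thus $\mathcal{P}(1/2,n_m/m)$ holds for large $m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\textnormal{\ref{local}}]
We may assume that $R$ is large. By (Q2),
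$$(\rho-6)|k|\leq|\Psi_{1,k}(x+\rho)-\Psi_{1,k}(x)|\leq(\rho+6)|k|.$$
Since $|w|\leq8$, property $\mathcal{P}(16,R)$ holds. Let $j$ be the largest integer such that $C_0^j\leq R^{1/4}$. Applying Lemma~\ref{halving} $j$ times we obtain $\mathcal{P}(2^{4-j},RC_0^{-j})$. The set $V(2^{4-j},RC_0^{-j})$ contains the disc of radius $R^{3/4}/22>\sqrt R$, and $2^{4-j}\leq CR^{-a}$.
\end{proof}

\subsubsection{Construction of the change of variables}

Let $A_1,A_2\in\M_K$ satisfy \eqref{data}. We use the superscripts $1$ and $2$ for the objects associated with them. If $u\in W^{1,2}(B_3)$ is an $A_2$-solution, let $Pu$ be the $A_1$-solution in $B_3$ with the same trace on $\partial B_3$. If $f\in W^{1,2}(B_3)$ is a complex solution for $A_2$, let $Pf$ be the complex solution for $A_1$ whose real part is $P\Re f$ and whose imaginary part agrees with that of $f$ at $z=2$. Then $P$ is real linear and fixes the constants.

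\begin{lem}\label{exterior}
There exists $s>0$, depending on $\Omega$ and $K$ only, such that
\begin{equation}\label{ext1}
\|Pu-u\|_{L^2(B_3\setminus\Omega)}\leq C\eps^s\|\nabla u\|_{L^2(B_3)}
\end{equation}
and, in $B_1$, for any $k$ and any $|c|=1$,
\begin{equation}\label{ext2}
|Pf^2_c(\cdot,k)-f^1_c(\cdot,k)|\leq C\eps^s|k|e^{C|k|},\qquad|PF^2_c-F^1_c|\leq C\eps^s.
\end{equation}
\end{lem}

\begin{proof}
Let $\phi\in L^2(B_3)$ vanish in $\Omega$, and let $q\in W^{1,2}_0(B_3)$ solve $-\dive(A_1\nabla q)=\phi$. Set $g_1=A_1\nabla q\cdot\nu$ and $g_2=A_2\nabla u\cdot\nu$ on $\partial\Omega$. Using the equations and the symmetry of $\ND(A_2)$, we find
$$\int\phi\,(Pu-u)=\int_\Omega(A_2-A_1)\nabla q\cdot\nabla u=\langle g_2,(\ND(A_1)-\ND(A_2))g_1\rangle.$$
By Meyers' interior estimate, for some $p>2$ the $L^p(\Omega)$ norms of $\nabla q$ and $\nabla u$ are at most $C\|\phi\|_{L^2}$ and $C\|\nabla u\|_{L^2(B_3)}$ respectively. The same bounds hold for $g_1$ and $g_2$ in the dual of $W^{1/p,p'}(\partial\Omega)$, hence in $W^{-t,2}(\partial\Omega)$ for a fixed $t\in(1/p,1/2)$. We interpolate between \eqref{data} and the uniform bound on the natural norm. The norm of $\ND(A_1)-\ND(A_2)$ from $W^{-t,2}$ to $W^{t,2}$ is then at most $C\eps^{1-2t}$, and \eqref{ext1} follows with $s=1-2t$.

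Let $f=f^2_c(\cdot,k)$. By Lemma~\ref{cgo}(i) and the Caccioppoli inequality for $f-c$, we have $\|Df\|_{L^2(B_3)}\leq C|k|e^{C|k|}$. The function $Pf-f$ is holomorphic in $1<|z|<3$ and real at $z=2$. So \eqref{ext1} gives $|Pf-f|\leq C\eps^s|k|e^{C|k|}$ for $3/2\leq|z|\leq5/2$.

Take $\chi\in C_0^\infty(B_{5/2})$ equal to $1$ in $B_{3/2}$. Lemma~\ref{cgo}(iv), for $A_1$, applies to $h=\chi Pf+(1-\chi)f-f^1_c(\cdot,k)$ with $\gamma=(Pf-f)\dbar\chi$. This gives the first estimate in \eqref{ext2}. The second follows by differentiating at $k=0$.
\end{proof}

\begin{prop}\label{coordinates}
Let $A_1,A_2\in\M_K$ be smooth in $\C$ and satisfy \eqref{data}. If $\eps\leq C^{-1}$, there exists $\Phi\in\G$ such that
$$|F^1_c-F^2_c\circ\Phi|\leq C|\log\eps|^{-a}\quad\text{in }\Omega,\text{ for any }|c|=1.$$
\end{prop}

\begin{proof}
\emph{Step 1. Matching the points.} Fix $z\in B_1$. For $\xi\in\{1,i\}$ define $U_\xi(k)$ by
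$$\Re\big(\xi\,(Pf^2_c(\cdot,k))(z)\big)=\Re(c\,U_\xi(k)).$$
By Lemma~\ref{cgo}(iii), $U_\xi$ is an exact solution of \eqref{vekua} for $A_2$, and $U_\xi(0)=\xi$. By \eqref{ext2} and \eqref{d1},
$$|U_\xi(k)-Y^1(z,k)\xi|\leq C\eps^s|k|e^{C|k|},\qquad|Y^1(z,k)\xi|\geq e^{-4|k|}.$$
Let $R$ be a sufficiently small fixed multiple of $|\log\eps|$. For $\eps$ small and $|k|\leq R$ it follows that $U_\xi(k)\neq0$ and
$$\left|\frac1k\log\frac{U_\xi(k)}{\xi}-H^1_\xi(z,k)\right|\leq\eps^{s/2}.$$
Since $|H^1_\xi(z,k)|\leq4$, Proposition~\ref{local} applies to $A_2$ and $U_\xi$. It provides points $w_\xi(k)\in\overline{B_8}$ such that, for $|k|\leq\sqrt R$,
\begin{equation}\label{match}
|H^2_\xi(w_\xi(k),k)-H^1_\xi(z,k)|\leq\eps^{s/2},\qquad|w_\xi(k)-w_\xi(0)|\leq CR^{-a}.
\end{equation}

We show that $w=w_1(0)$ and $w'=w_i(0)$ are close. Assume that $w\neq w'$ and let $E(k)=\Psi^2_{1,k}(w)-\Psi^2_{1,k}(w')$. By \eqref{d1}, \eqref{d3} and \eqref{match}, for both values of $\xi$ we have $|\Im\Psi^2_{1,k}(w_\xi(k))-\Im\Psi^1_{1,k}(z)|\leq C$. Therefore, by (Q2),
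$$|\Im E(k)|\leq C+C|k|R^{-a},\qquad|E(k)|\geq C^{-1}|k|\,|w-w'|^K.$$
Near the origin $E(k)=F^2_k(w)-F^2_k(w')+O(|k|^2)$, and the leading term is an invertible real linear function of $k$. Since $E$ has no other zeros, its winding number on the circle $|k|=\sqrt R$ is not zero. So $E$ is purely imaginary at some point of this circle, and there the two inequalities give $|w-w'|\leq CR^{-a}$.

We now use \eqref{match} at $k=0$ for both values of $\xi$, together with \eqref{H0}. We obtain $|F^1_c(z)-F^2_c(w)|\leq CR^{-a}$ for $|c|=1$. Let $\Phi_0=(F^2_1)^{-1}\circ F^1_1$, which is a $K^2$-quasiconformal homeomorphism of $\C$. Taking $c=1$ and using (Q2), we get $|\Phi_0(z)-w|\leq CR^{-a}$. Hence
\begin{equation}\label{phi0}
|F^1_c-F^2_c\circ\Phi_0|\leq CR^{-a}\quad\text{in }B_1,\text{ for any }|c|=1.
\end{equation}

\emph{Step 2. Fixing the boundary.} By Lemma~\ref{exterior}, the $L^2(B_1\setminus\Omega)$ norm of $\Re(F^1_c-F^2_c)$ is at most $C\eps^s$. This function is uniformly H\"older continuous and $\partial\Omega$ is Lipschitz, so it is bounded by $C\eps^a$ in $B_1\setminus\Omega$. Given $z\in B_1\setminus\Omega$, choose $|c|=1$ such that $F^2_c(\Phi_0(z))-F^2_c(z)$ is real. Then \eqref{phi0} and (Q2) give
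$$|\Phi_0(z)-z|\leq\delta^2\quad\text{in }B_1\setminus\Omega,\qquad\text{where }\delta=CR^{-a}.$$

Let $\Omega_r$ be the $r$-neighbourhood of $\Omega$. If $z\in B_1\setminus\Omega_\delta$, both $z$ and $\Phi_0(z)$ lie outside $\overline\Omega$, so $\Phi_0$ is holomorphic there. By Cauchy's estimate, $|\Phi_0'-1|\leq C\delta$ in $\Omega_{3\delta}\setminus\Omega_{2\delta}$. Take $\chi\in C_0^\infty(\Omega_{3\delta})$, equal to $1$ in $\Omega_{2\delta}$, with $0\leq\chi\leq1$ and $|\nabla\chi|\leq C/\delta$. Set
$$\Phi_1(z)=z+\chi(z)(\Phi_0(z)-z).$$
For small $\delta$ this map is $2K^2$-quasiregular. It is the identity outside $\Omega_{3\delta}$, so it is a homeomorphism by (Q3). Moreover $|\Phi_1-\Phi_0|\leq\delta^2$ in $B_1$.

Since $\Omega$ is Lipschitz, there is a smooth compactly supported vector field $X$, transversal to $\partial\Omega$, such that $\Theta(z)=z+\delta X(z)$ satisfies $\Theta(\Omega)\supset\Omega_{3\delta}$ for all small $\delta$. Then $\Phi=\Theta^{-1}\circ\Phi_1\circ\Theta$ belongs to $\G$, and $|\Phi-\Phi_0|\leq C\delta^a$ in $\Omega$. We conclude by \eqref{phi0} and (Q2).
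\end{proof}

\subsubsection{From two solutions to all solutions}

It remains to show that $F_1$ and $F_i$ control the distance $d$ with a H\"older modulus. Let $A\in\M_K$. For a square $Q$, let $3Q$ be the concentric square of triple side, and set
$$\Exc(u,Q)=\min_{c\in\C}\int_{3Q}|\nabla(u-\Re F_c)|^2.$$
We call $\mathcal{D}_m(Q)$ the subdivision of $Q$ into $4^m$ equal squares.

\begin{lem}\label{excess}
There exists $m_0$, depending on $K$ only, such that for any square $Q$ and any $A$-solution $u\in W^{1,2}(3Q)$
$$\sum_{Q'\in\mathcal{D}_{m_0}(Q)}\Exc(u,Q')\leq\frac12\Exc(u,Q).$$
\end{lem}

\begin{proof}
Suppose that this fails for every integer $m$ in place of $m_0$. We subtract the optimal $\Re F_c$, rescale $Q$ to the unit square $Q_0$ and normalize. We obtain $A_m$-solutions $u_m$, with zero mean and $\int_{3Q_0}|\nabla u_m|^2=1$, for which the sum over $\mathcal{D}_m(Q_0)$ exceeds $1/2$.

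Since $F_c$ is injective for $c\neq0$, the space of the rescaled functions $F_c$, normalized to vanish at $0$, has a basis $E_m$, $E'_m$ with $E_m(1)=1$ and $E'_m(1)=i$. Along a subsequence, $A_m$ $G$-converges locally to some $A_\infty$, $u_m\rightharpoonup u$, and $E_m\to E$, $E'_m\to E'$ locally uniformly. By (G1) and (Q1), the pair $E$, $E'$ satisfies the assumptions of (Q5).

Hence $\nabla u$ is a combination of $\nabla\Re E$ and $\nabla\Re E'$ with measurable coefficients. It can then be approximated in $L^2(3Q_0)$ by combinations with uniformly continuous coefficients. The squares $3Q'$, for $Q'\in\mathcal{D}_l(Q_0)$, overlap at most $9$ times. So for some $l\geq1$ there are real numbers $b_{Q'}$, $b'_{Q'}$ such that
$$\sum_{Q'\in\mathcal{D}_l(Q_0)}\int_{3Q'}|\nabla(u-b_{Q'}\Re E-b'_{Q'}\Re E')|^2<\frac1{18K^2}.$$
By the convergence of the energies in (G1), the same sum for $u_m$, $E_m$, $E'_m$ is less than $1/18$ when $m$ is large. Subdividing further increases the sum of the excesses at most by the factor $9$. This is a contradiction.
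\end{proof}

\begin{prop}\label{conversion}
Let $A\in\M_K$, $B\in\M_{4K^3}$ and $0<\eta\leq1$. Suppose that there are complex solutions $F'_1$, $F'_i$ for $B$ in $\Omega$ such that $|F'_c-F_c|\leq\eta$ in $\Omega$ for $c=1,i$. Then $d(A,B)\leq C\eta^a$.
\end{prop}

\begin{proof}
Let $v=v(A;f,g)$ and $v'=v(B;f,g)$, with data of norm at most $1$. Let $q=v(A;\phi,0)$, where $\phi$ has zero mean and $\|\phi\|_{L^2(\Omega)}\leq1$. Then
$$\int_\Omega\phi\,(v'-v)=\int_\Omega X\cdot\nabla q,\qquad X=(A-B)\nabla v',$$
and $\|X\|_{L^p(\Omega)}\leq C$ for some $p>2$. We have to bound this integral by $C\eta^a$.

Extend $F'_c$ to all $c$ by real linearity, and write $F_c=u+i\tilde u$ and $F'_c=u'+i\tilde u'$. By the symmetry of $A$ and $B$,
$$X\cdot\nabla u=\nabla v'\cdot J\nabla(\tilde u'-\tilde u)+B\nabla v'\cdot\nabla(u'-u).$$
We multiply by $\zeta\in C_0^\infty(\Omega)$, integrate by parts and use the equation for $v'$. This gives
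\begin{equation}\label{tartar}
\left|\int\zeta\,X\cdot\nabla\Re F_c\right|\leq C\eta|c|\,\|\zeta\|_{C^1}.
\end{equation}

Let $r=2^{-j}$, $j\geq0$, and consider the dyadic squares $Q$ of side $r$ with $3Q\subset\Omega$. They cover $\Omega$ up to a set of measure $Cr$. On $3Q$, the $A$-solution $q_Q$ with the same trace as $q$ satisfies $\|\nabla(q-q_Q)\|_{L^2(3Q)}\leq Cr\|\phi\|_{L^2(3Q)}$. We apply Lemma~\ref{excess} $j$ times to each $q_Q$. The squares $Q$ are thereby divided into squares $Q'$ of side $r_1=r^{1+m_0}$, and there are numbers $c(Q')$ such that
$$\sum_{Q'}\int_{Q'}|\nabla(q-\Re F_{c(Q')})|^2\leq Cr.$$
By (Q2), the area of $F_c(Q')$ is at least $C^{-1}|c|^2r_1^{2K}$. This area equals $\int_{Q'}A\nabla\Re F_c\cdot\nabla\Re F_c$. Therefore $|c(Q')|\leq Cr_1^{-K}$.

Choose $\zeta_{Q'}\in C_0^\infty(Q')$ with values in $[0,1]$, equal to $1$ outside a set of measure $r|Q'|$, and with $\|\zeta_{Q'}\|_{C^1}\leq C/(rr_1)$. We decompose
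$$\nabla q=\Big(1-\sum\zeta_{Q'}\Big)\nabla q+\sum\zeta_{Q'}\nabla(q-\Re F_{c(Q')})+\sum\zeta_{Q'}\nabla\Re F_{c(Q')}.$$
We use H\"older's inequality for the first two terms, and \eqref{tartar} for each of the at most $Cr_1^{-2}$ terms in the last sum. Thus
$$\left|\int_\Omega X\cdot\nabla q\right|\leq C\left(r^{1/2-1/p}+r^{1/2}+\eta\,r^{-1}r_1^{-K-3}\right).$$
It is enough to take $r$ comparable to a small power of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\textnormal{\ref{main}}]
Since $d$ is bounded on $\M_K$, we may assume that $\eps$ is small. Suppose first that $A_1$ and $A_2$ are smooth in $\C$, and let $\Phi$ be given by Proposition~\ref{coordinates}. The estimate follows from Proposition~\ref{conversion} with $A=A_2$, $B=\Phi_\ast A_1$ and $F'_c=F^1_c\circ\Phi^{-1}$.

In general, we approximate $A_1$, $A_2$ in $L^1(\Omega)$ by smooth tensors $A'_1,A'_2\in\M_K$ equal to $I$ near $\partial\Omega$. By (Q1), uniformly for $\Phi\in\G$,
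$$\|\Phi_\ast A_1-\Phi_\ast A'_1\|_{L^1(\Omega)}\leq C\int_\Omega|A_1-A'_1|\det D\Phi\leq C\|A_1-A'_1\|^a_{L^1(\Omega)}.$$
So, by (G3), we may choose the approximations in such a way that $\|\ND(A'_1)-\ND(A'_2)\|\leq2\eps$, $d(A_2,A'_2)\leq\eps$, and $d(\Phi_\ast A_1,\Phi_\ast A'_1)\leq\eps$ for every $\Phi\in\G$. The smooth case and the triangle inequality complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\textnormal{\ref{divfree}}]
By Theorem~\ref{main} it is enough to show that, for divergence-free tensors satisfying \eqref{data} and for every $\Phi\in\G$,
\begin{equation}\label{nogauge}
d(A_1,A_2)\leq C\omega^a,\qquad\text{where }\omega=d(\Phi_\ast A_1,A_2)+\eps.
\end{equation}
We may assume that $\omega$ is small. Each coordinate function $x_l$ is a solution for both tensors. The current $g=A_1\nabla x_l\cdot\nu$ is the normal trace of a bounded divergence-free field, so $\|g\|_{L^\infty(\partial\Omega)}\leq K$. Let $v=v(A_2;0,g)$. The functions $v$ and $x_l\circ\Phi^{-1}$ are uniformly H\"older continuous in $\overline\Omega$.

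Up to a constant, $v-x_l$ has $L^2(\partial\Omega)$ norm at most $C\eps$. By H\"older continuity and the maximum principle, its oscillation in $\overline\Omega$ is at most $C\eps^a$. On the other hand, $x_l\circ\Phi^{-1}$ is the potential produced by $g$ for the tensor $\Phi_\ast A_1$. Up to a constant, $x_l\circ\Phi^{-1}-v$ therefore has $L^2(\Omega)$ norm at most $C\omega$, and so its oscillation is at most $C\omega^a$.

Since $\Phi$ fixes $\partial\Omega$, we deduce that $|\Phi^{-1}(z)-z|\leq C\omega^a$ in $\Omega$. By (Q2) we may apply Proposition~\ref{conversion} with $A=A_1$, $B=\Phi_\ast A_1$ and $F'_c=F^1_c\circ\Phi^{-1}$. This gives $d(A_1,\Phi_\ast A_1)\leq C\omega^a$, and \eqref{nogauge} follows.
\end{proof}

\appendix

\section{Appendix}

We prove that the logarithmic rate is optimal by adapting the counting argument of Mandache, \cite{Man}.

\begin{proof}[Proof of Proposition~\textnormal{\ref{optimal}}]
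Fix a disc $D$ with $\overline D\subset\Omega$. Let $E$ be the cofactor matrix of the Hessian of a nonzero function in $C_0^\infty(Q_0)$, so small that $I+E$ is $K$-elliptic. Then $\dive E=0$. Since $E\not\equiv0$, there is $\phi\in C_0^\infty(Q_0)$ with $\int E\nabla\phi\cdot\nabla\phi\neq0$.

For small $\delta$, the disc $D$ contains a family of at least $C^{-1}\delta^{-2}$ disjoint squares $Q$ of side $\delta$. Let $E_Q$ and $\phi_Q$ be the copies of $E$ and $\phi$ on $Q$. For every subfamily $S$ we set $A_S=I+\sum_{Q\in S}E_Q$.

Let $Q\in S\setminus S'$, and put $f=-\dive(A_S\nabla\phi_Q)$ and $f'=-\dive(A_{S'}\nabla\phi_Q)$. Their $L^2$ norms are at most $C/\delta$. By the symmetry of the solution operators,
$$\int_\Omega f'\,\big(v(A_S;f,0)-v(A_{S'};f,0)\big)=\int_\Omega(f'-f)\phi_Q=-\int E\nabla\phi\cdot\nabla\phi.$$
Hence $d(A_S,A_{S'})\geq C^{-1}\delta^2$ whenever $S\neq S'$.

Next let $h_g=v(I;0,g)$. For $A=A_S$ we have
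$$\langle g',(\ND(A)-\ND(I))g\rangle=-\int_D(A-I)\nabla v(A;0,g)\cdot\nabla h_{g'}.$$
Moreover, $\nabla v(A;0,g)-\nabla h_g$ is a uniformly bounded linear function of $\nabla h_g|_D$. So the left hand side equals $\beta_S(\nabla h_g|_D,\nabla h_{g'}|_D)$, for a bilinear form $\beta_S$ on $L^2(D,\R^2)$ of norm at most $C$.

Since $h_g$ is harmonic in $\Omega$, the field $\nabla h_g|_D$ lies within $Ce^{-am}\|g\|_{L^2(\partial\Omega)}$ of the $2m$-dimensional space of the gradients of harmonic polynomials of degree at most $m$. The restrictions of the forms $\beta_S$ to this space belong to a ball of radius $C$ in a normed space of dimension $4m^2$. Such a ball is covered by $e^{Cm^3}$ balls of radius $e^{-am}$.

We take $\delta^{-2}$ to be a large fixed multiple of $m^3$, so that there are more subfamilies than balls. Then two distinct subfamilies $S$, $S'$ satisfy
$$\|\ND(A_S)-\ND(A_{S'})\|\leq\eps,\qquad\eps=Ce^{-am},$$
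while $d(A_S,A_{S'})\geq C^{-1}m^{-3}\geq C^{-1}|\log\eps|^{-3}$. This is the first inequality. For $m$ large the second follows from it and from \eqref{nogauge}.
\end{proof}

\end{document}
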